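# Hilbert-Kunz theory for plane curves, via dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\mapsto e_n$ be the Hilbert-Kunz function of a degree $d$ plane curve in characteristic $p$, with respect to a homogeneous ideal $J$, and put $q=p^n$. For a smooth curve Brenner showed that $e_n-\mu q^2$ is bounded, and that it is eventually periodic over $\overline{\mathbb F}_p$. We describe this term over any algebraically closed field. Along arithmetic progressions it is a constant plus a sum of characteristic functions of return sets of polynomial dynamical systems. Every return set occurs, already for three-generated ideals on Fermat curves.

When $J=(x,y,z)$, every return set over $\mathbb F_p(\theta)$ can be read off from the Hilbert-Kunz function of an irreducible plane curve. In particular the Hilbert-Kunz series of a plane curve can be transcendental. Furthermore, deciding whether $\mu=3d/4$ is at least as hard as Skolem's problem on zeros of linear recurrences. The main tool is a rank 2 bundle whose successive pull-backs by Frobenius carry out a prescribed computation.

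## Introduction

Fix an algebraically closed field $F$ of characteristic $p>0$, a form $h$ of degree $d$ in $A=F[x,y,z]$, and a homogeneous ideal $J$ with $A/(J,h)$ finite dimensional. For $q=p^n$ put $e_n=\dim A/(J^{[q]},h)$, and let $\mu=\lim e_n/q^2$.

### Problem: What can the sequence $e_n-\mu q^2$ be?

For a nodal cubic, Monsky [10] showed that it is $\alpha q-R$, with $R$ determined by $q$ mod 3. In any degree, Brenner [2] and Trivedi [13] expressed $\mu$ through the Frobenius pull-backs of a kernel bundle. Brenner [3] proved that for a smooth curve the sequence is bounded, and is eventually periodic when $F=\overline{\mathbb F}_p$. Monsky [9] extended this to irreducible curves with $J=(x,y,z)$, where a periodic multiple of $q$ may also appear. (In higher dimension $\mu$ itself can be irrational or transcendental [4, 14]. For curves it is rational.)

Periodicity over $\overline{\mathbb F}_p$ comes from the action of Frobenius on the finitely many rational points of a moduli space. That argument says nothing about larger fields, or about which dynamical systems arise, and it is remarked in [10] that the periodic terms are out of practical reach. A few of the systems are known. For example, Monsky [8] finds $\mu$ for the curves $z^4=xy(x+y)(x+\lambda y)$ by iterating a rational function.

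We show that all polynomial dynamical systems arise. A *return set over $F$* is a set
$$\mathcal N=\{\nu\ge 0:\ \Phi^\nu(\xi)\in Y\},$$
where $\Phi:F^N\to F^N$ is a polynomial map, $\xi\in F^N$, and $Y$ is Zariski closed. These sets are the subject of the dynamical Mordell-Lang problem. Our results hold for every $p$, except where noted.

1. For every return set $\mathcal N$ there are a Fermat curve and a three-generated $J$ such that, for $n=m\nu$, $e_n-\mu q^2$ takes one value when $\nu\in\mathcal N$ and a smaller value otherwise (Theorem 3.2). Conversely, on any smooth curve $e_n-\mu q^2$ is built from return sets (Theorem 3.4).

2. Suppose $\mathcal N$ is a return set over $\overline{\mathbb F_p(\theta)}$, with $\theta$ transcendental. Then there is an irreducible plane curve, with $J=(x,y,z)$, for which $e_n-\frac34dq^2$ is bounded and, for $n=n_0+m\nu$, exceeds a fixed threshold exactly when $\nu\in\mathcal N$ (Theorem 4.2). So the periodicity theorems of [3] and [9] fail over larger fields.

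3. For such $\mathcal N$ one can write down an irreducible plane curve that has $\mu=3d/4$ exactly when $\mathcal N$ is empty (Theorem 4.3). For odd $p$ there is a similar result for ideals on the single curve $x^4+y^4+z^4=0$ (Theorem 3.5), in sharp contrast with the cubics of [10].

We do not prove that $\mu$ is uncomputable. What follows from the third result is that an algorithm for $\mu$ would solve Skolem's problem, which is open [7].

Our bundles are parabolic bundles on $\mathbb P^1$, and the function $\delta$ of section 1 is a form of the syzygy gap fractal of Han, Monsky and Teixeira [11, 12]. Lemma 1.4 is a classical elementary transformation, and the arithmetic of section 2 is in the spirit of von Staudt's constructions and Hua's identity. The new idea is to write a program in the $p$-adic digits of the parabolic weights, so that Frobenius executes it.

## 1. Bundles attached to weighted lines

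Let $t$ be the coordinate on $\mathbb P^1$, and let $S$ be a finite subset of $F$. A *configuration* $\lambda$ attaches a line $\lambda_a\subset F^2$ to each $a\in S$. We identify the line through $(u,1)$ with $u$ and the remaining line with $\infty$, and we write $\lambda^q$ for the configuration $(\lambda_a^q)$. A *weight* is a function $w:S\to\mathbb Q_{\ge0}$. For any function $w$ on $S$ we set $|w|=\sum|w_a|$. The characteristic function of $\Sigma\subset S$ is $1_\Sigma$.

Let $\pi:X\to\mathbb P^1$ be a finite map from a smooth projective curve. For $P$ over $a\in S$, let $v_P$ be the valuation at $P$ with $v_P(t-a)=1$. We always take $X$ so ramified that $w_a/2$ is a value of each such $v_P$.

**Definition 1.1.** $V(\lambda,w)$ is the sheaf on $X$ of elements of $F(X)^2$ satisfying the following conditions. They are regular at points not lying over $S$. At $P$ over $a$, write the element as $f\sigma+f'\sigma'$, where $\sigma,\sigma'$ is a basis of $F^2$ with $\sigma\in\lambda_a$. Then
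$$v_P(f)\ge -w_a/2,\qquad v_P(f')\ge w_a/2 .$$

The choice of basis is irrelevant. This is a rank 2 bundle with trivial determinant, and its formation commutes with enlarging $X$. Applying one element of $GL_2(F)$ to all the $\lambda_a$ gives an isomorphic bundle. Writing $V^{[q]}$ for pull-back by the $n$th iterate of the absolute Frobenius, we have
$$V(\lambda,w)^{[q]}=V(\lambda^q,qw).$$

**Definition 1.2.** If $V=V(\lambda,w)$ is strongly semistable, then $\delta(\lambda,w)=0$. Otherwise some $V^{[q]}$ has a line subbundle $\mathcal L$ of positive degree, and $\delta(\lambda,w)=2\deg\mathcal L/(q\deg\pi)$.

Strong semistability is unaffected by finite pull-back, and a rank 2 bundle has at most one destabilizing subbundle. So $\delta$ depends neither on $q$ nor on $X$.

**Lemma 1.3.**

1. $\delta(\lambda^q,qw)=q\,\delta(\lambda,w)$.
2. $|\delta(\lambda,w)-\delta(\lambda,w')|\le|w-w'|$. In particular $\delta(\lambda,w)\le|w|$.
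3. Suppose $w$ is integral. Let $E(\lambda,w)\subset\mathcal O_{\mathbb P^1}^2$ consist of the sections that lie in $\lambda_a$ modulo $(t-a)^{w_a}$ for each $a$. Then $E(\lambda,w)\cong\mathcal O(-k)\oplus\mathcal O(-k')$ with $k+k'=|w|$ and $|k-k'|=\delta(\lambda,w)$.
4. Suppose $w$ is supported on $\{a,b\}$. Then $\delta(\lambda,w)$ is $w_a+w_b$ if $\lambda_a=\lambda_b$, and is $|w_a-w_b|$ otherwise.

*Proof.* Part (1) is clear. For (2), let $Z=\frac12\sum|w_a-w_a'|\,\pi^*(a)$. Each of the two bundles, twisted by $-Z$, is contained in the other, and the same holds after pulling back by Frobenius. For (3), $V(\lambda,w)$ is a twist of $\pi^*E(\lambda,w)$. In (4), a basis of $F^2$ adapted to $\lambda_a$ and $\lambda_b$ splits $V(\lambda,w)$ into two line bundles. ∎

**Lemma 1.4.** Let $a,b\in S$ with $\lambda_a\ne\lambda_b$, and suppose $w_c\le1$ for every other $c\in S$. Let $\kappa$ be a positive integer and put $\rho=\big((t-a)/(t-b)\big)^\kappa$. Define $\lambda'$ and $w'$ as follows.

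1. $w'_a=|w_a-\kappa|$. The line $\lambda'_a$ is $\lambda_a$ if $w_a\ge\kappa$, and is $\lambda_b$ if $w_a<\kappa$. The same rule applies with $a$ and $b$ interchanged.
2. For $c\neq a,b$, $w'_c=w_c$, and $\lambda'_c$ is the image of $\lambda_c$ under the linear map $g_c$ that is $\rho(c)$ on $\lambda_a$ and $1$ on $\lambda_b$. That is,
$$\frac{\lambda'_c-\lambda_b}{\lambda'_c-\lambda_a}=\rho(c)\,\frac{\lambda_c-\lambda_b}{\lambda_c-\lambda_a}.$$

If $\sqrt\rho\in F(X)$, then $V(\lambda,w)\cong V(\lambda',w')$. In any case $\delta(\lambda,w)=\delta(\lambda',w')$.

*Proof.* Let $g$ be the automorphism of $F(X)^2$ that multiplies $\lambda_a$ by $\sqrt\rho$ and $\lambda_b$ by $1/\sqrt\rho$. It is regular and invertible away from the points over $a$ and $b$.

Over $a$, take $\sigma\in\lambda_a$ and $\sigma'\in\lambda_b$. Then $g$ turns the conditions of Definition 1.1 into $v_P(f)\ge-(w_a-\kappa)/2$ and $v_P(f')\ge(w_a-\kappa)/2$. This gives (1) at $a$, and $b$ is treated in the same way.

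Over $c$, $g$ is a scalar unit times $g_c\,(1+(t-c)G)$ with $G$ regular. Since $w_c\le1$, the last factor and its inverse preserve the conditions at $c$. This gives (2). The final assertion follows by enlarging $X$. ∎

## 2. Programs, and how Frobenius runs them

We first put return sets into a convenient form.

**Lemma 2.1.** Every return set over $F$ is the set of $\nu$ for which the first coordinate of $\Phi^\nu(\xi)$ vanishes, for some $\xi$ and some $\Phi$ with coefficients in $\mathbb F_p$. When $p=2$ we may take the components of $\Phi$ to be polynomials in the squares of the variables. When $F=\overline{\mathbb F_p(\theta)}$ we may take $\xi\in\mathbb F_p[\theta]^N$.

*Proof.* The given data are defined over a finitely generated field $F_0$. Let $g_1,\dots,g_k$ be equations for $Y$ over $F_0$. As $[F:F_0]=\infty$, we can choose $\tau_i\in F$ linearly independent over $F_0$, and replace the $g_i$ by the single equation $g=\sum\tau_ig_i$.

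When $F=\overline{\mathbb F_p(\theta)}$ we instead take $F_0$ finite over $\mathbb F_p(\theta)$, and use a basis to rewrite the system over $\mathbb F_p(\theta)$. We then merge the equations two at a time, using $g_1^2-\theta g_2^2$.

In either case, make the coefficients of $\Phi$ and $g$ into extra coordinates that $\Phi$ leaves fixed. In the second case, homogenize $\Phi$ and $g$ so as to clear the denominators of $\xi$. Then adjoin $g$ as a new first coordinate. Now $\Phi$ commutes with the $p$th power map. So when $p=2$, squaring each component of $\Phi$ leaves the return set unchanged. ∎

From now on $\Phi$ is as in the lemma. Fix $\omega\in\overline{\mathbb F}_p$ with $\omega\ne0,1$.

**Definition 2.2.** A *machine* has a finite set $S$ of registers. Register $a$ holds a value $\lambda_a\in F\cup\{\infty\}$. Three registers $a_0,b_0,c_0$ are distinguished. There are four kinds of instruction.

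- *Test*$(a,b)$ changes nothing.
- *Copy*$(a,b)$ replaces $\lambda_a$ by $\lambda_b$.
- *Turn* replaces $\lambda_{c_0}$ by its image under the linear map that is $\omega$ on the line $\lambda_{a_0}$ and $1$ on the line $\lambda_{b_0}$.
- *Wait* changes nothing.

The *pair* of a Test or Copy is $\{a,b\}$. The pair of Turn is $\{a_0,b_0\}$, and Wait has no pair. An instruction *fails* if the two registers of its pair hold the same value.

A register is *blank* if it holds $\infty$. We reserve three registers to hold $0$, $1$ and $\infty$ permanently. We use Copy only to erase a finite value or to write a finite value into a blank register, and such a Copy never fails. To *compute* a quantity is to write it into a blank register, with all other registers restored at the end. We allow ourselves as many blank registers as we need.

**Lemma 2.3.** Suppose two registers hold finite values $u$ and $v$.

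1. Any given $\mathbb F_p(\omega)$-linear combination of $u$ and $v$ is computed by a program that never fails.
2. There is a program computing $u^2/v$ that does not fail if $v\ne0$ and $v\ne(1-\omega)u$.

*Proof.* If $a_0,b_0,c_0$ hold $\infty,v,u$, then Turn produces $\omega u+(1-\omega)v$. So we can multiply by $\omega$ and by $1-\omega$. These have finite order, so we can also divide by them. Hence we can add, and (1) follows.

For (2), compute $v'=(v-(1-\omega)u)/\omega$, which is nonzero. If $a_0,b_0,c_0$ hold $0,v',u$, then Turn produces
$$\frac{uv'}{(1-\omega)u+\omega v'}=\frac u\omega-\frac{1-\omega}{\omega}\cdot\frac{u^2}{v}.$$
Now use (1). ∎

**Lemma 2.4.** There is a program, depending only on $\Phi$, with the following property. Let $K$ be a subfield of $F$ containing $\omega$, let $\xi\in K^N$, and let $\tau\in F\setminus K$. If $N$ registers hold $\xi$ and another holds $\tau$, the program replaces $\xi$ by $\Phi(\xi)$, restores all other registers, and does not fail.

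*Proof.* Suppose $u,v\in K$. Two uses of Lemma 2.3(2) give first $1/(v+\tau)$ and then $u^2(v+\tau)$. Neither fails, because $v+\tau\notin K$. In the same way we get $u^2\tau$, and so we get $u^2v$.

This yields all polynomials over $\mathbb F_p$ in the squares of the $\xi_i$, which is enough when $p=2$. For odd $p$ we use $2uv=(u+1)^2v-u^2v-v$. Having computed $\Phi(\xi)$, we erase $\xi$, copy $\Phi(\xi)$ into its place, and erase the rest. ∎

We now identify the registers with distinct points of $\overline{\mathbb F}_p^{\,*}$. Choose $a_0\ne b_0$, and let $\kappa'$ be twice an integer that is prime to $p$ and exceeds $\#S+2$. Place $c_0$ at a point where $\big((t-a_0)/(t-b_0)\big)^{\kappa'}$ takes the value $\omega$. Place the remaining registers at points where it takes the value $1$. Let $\mathbb F_{q_0}$ contain $\omega$ and all these points.

Give Turn the *exponent* $\kappa'$, and give each Test and Copy the exponent $2(q_0-1)$. Let $L$ be an upper bound for these exponents and for $5p$. Let $Q$ be a power of $q_0$ with $Q>4L\cdot\#S$.

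**Definition 2.5.** Consider an eventually periodic sequence of instructions, called steps $0,1,2,\dots$. Let $\kappa_a(s)$ be the exponent of step $s$ if $a$ belongs to its pair, and $0$ otherwise. Let $\varepsilon_a(s)$ be $-1$ if step $s$ is a Copy into $a$, and $1$ otherwise. The *weight at time $s$* is given by
$$w_a(s)=\sum_{j\ge s}\varepsilon_a(s)\cdots\varepsilon_a(j-1)\,\kappa_a(j)\,Q^{\,s-j-1}.$$

These are rational numbers, and they satisfy
$$Qw_a(s)=\kappa_a(s)+\varepsilon_a(s)\,w_a(s+1).\tag{1}$$
Suppose $j$ is the first step from $s$ on whose pair contains $a$. The $j$th term is positive and dominates the sum, so
$$\tfrac12Q^{\,s-j-1}<w_a(s)<2L\,Q^{\,s-j-1}.\tag{2}$$
If there is no such $j$, then $w_a(s)=0$. Thus $w(s)$ is a weight and $|w(s)|<2L\,\#S/Q<\frac12$. Moreover a register that is used sooner has a larger weight. These facts require only that the exponents lie in $[1,L]$.

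**Theorem 2.6.** Let $\lambda(s)$ be the contents of the registers after $s$ steps, and put $V_s=V\big(\lambda(s)^{Q^s},w(s)\big)$.

1. If none of the steps $0,\dots,s$ fails, then $V_s^{[Q]}\cong V_{s+1}$.
2. $V_0$ is strongly semistable if and only if no step fails.

*Proof.* We have $V_s^{[Q]}=V\big(\lambda(s)^{Q^{s+1}},Qw(s)\big)$. If step $s$ is Wait, this is $V_{s+1}$.

Otherwise let $\{a,b\}$ be the pair and $\kappa$ the exponent. For any other $c$ we have $Qw_c(s)=w_c(s+1)<1$, so Lemma 1.4 applies. Since $\kappa$ is even, $\sqrt\rho\in F(t)$. By equation (1) the new weight is $w(s+1)$.

By (1) again, $Qw_a(s)<\kappa$ exactly when the step is a Copy into $a$ and $w_a(s+1)>0$. (A line of weight $0$ plays no role.) Our choice of points and exponents makes $\rho(c)=1$, except that $\rho(c_0)=\omega$ for Turn. So Lemma 1.4 changes the lines just as the instruction does. The instructions commute with the $Q$th power map, and the first assertion follows.

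If no step fails, Lemma 1.3 gives $Q^s\delta(\lambda(0),w(0))\le|w(s)|<\frac12$ for all $s$. So $\delta(\lambda(0),w(0))=0$.

Suppose instead that step $s$ is the first to fail. By (1), $Qw(s)$ is within $\frac12$ of $\kappa\,1_{\{a,b\}}$. Parts (2) and (4) of Lemma 1.3 show that $V_s^{[Q]}$ has $\delta\ge2\kappa-\frac12>0$. ∎

In our programs a register changes between finite and blank at each Copy into it, and at no other time. So a register that returns to its original status has received an even number of Copies. If the steps repeat with period $M$ and each period restores the status of every register, it follows that
$$(Q^M-1)\,w_a(s)\in2\mathbb Z\quad\text{for all $s$ in the periodic range.}\tag{3}$$

## 3. Results for smooth curves

**Lemma 3.1.** Let $U$ be a rank $k$ bundle with trivial determinant on a smooth plane curve. For large $l$, $U(-(k+1)l)$ is the kernel of a surjection $\mathcal O(-kl)^{k+1}\to\mathcal O$, given by $k+1$ forms of degree $kl$.

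*Proof.* Take $l$ so large that $U^\vee(l)$ is globally generated. Failing to generate a given fibre is a codimension 2 condition on $k+1$ sections. So $k+1$ general sections generate the bundle. Dualizing gives $0\to U(-l)\to\mathcal O^{k+1}\to\mathcal O(kl)\to0$. ∎

**Theorem 3.2.** Let $\mathcal N$ be a return set over $F$. There is an $m>0$ with the following property. If $d=p^m-1$ and $h=x^d-y^d-z^d$, then there are an ideal $J$ generated by three forms, and constants $R$ and $\Gamma>0$, such that for $n=m\nu$ and all $\nu\ge0$,
$$e_n=\begin{cases}\mu q^2-R+\Gamma&\text{if }\nu\in\mathcal N,\\ \mu q^2-R&\text{if }\nu\notin\mathcal N.\end{cases}$$

*Proof.* Take $\Phi$ and $\xi$ as in Lemma 2.1. Put $K=\mathbb F_p(\omega,\xi)$ and choose $\tau\in F\setminus K$.

To the machine of Lemma 2.4 add a register $b_*$ holding $\xi_1+\tau$. Add further registers holding $\tau$, until the registers $b_1,\dots,b_k$ holding $\tau$ outnumber all the others. Let $a_\infty$ be the permanently blank register.

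The program begins with Test$(a_\infty,b_i)$ for $i=1,\dots,k$. It then replaces $\xi$ by $\Phi(\xi)$ and updates $b_*$. Repeat this program forever. Let $M$ be its length, put $p^m=Q^M$, and write $w=w(0)=w(M)$.

Let $X$ be the curve $h=0$, with $t=x/y$ and $u=z/y$, so that $u^d=t^d-1$. The map $\pi:X\to\mathbb P^1$ is totally ramified over each $a\in S$, with $u$ a local parameter, and $\mathcal O_X(1)=\pi^*\mathcal O(1)$. By (3) the bundles $V_s$ are defined on $X$. For $q=p^{m\nu}$, Theorem 2.6 gives
$$V_0^{[q]}\cong V(\lambda,w),\qquad\lambda=\lambda(M\nu)^q .$$
Apply Lemma 3.1 to $V_0$, and let $J$ be generated by the resulting three forms of degree $2l$.

We have $\pi_*\mathcal O_X=\bigoplus_{0\le i<d}\mathcal O(-i)$. Write $\pi_*V_0^{[q]}=\bigoplus_{j=1}^{2d}\mathcal O(-k_j)$. Since $V_0^{[q]}$ has degree $0$, $\sum k_j=2\sum i$. Taking sections in the pulled back kernel sequence shows that $(1-T)^2$ times the Hilbert series of $A/(J^{[q]},h)$ is
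$$\sum_iT^i-3\sum_iT^{i+2lq}+\sum_jT^{k_j+3lq}.$$
Differentiating twice at $T=1$ gives
$$e_n=3dl^2q^2+\tfrac12\sum k_j^2-\sum i^2.\tag{4}$$

To find the $k_j$, decompose $\pi_*V(\lambda,w)$ under the automorphisms $u\mapsto\zeta u$. The $i$th summand consists of the sections in $u^iF(t)^2$. Put $\Sigma_i=\{a:dw_a/2>i\}$, which is empty for $i\ge d/4$. Definition 1.1 shows that for $i<d/2$ the $i$th and $(d-1-i)$th summands are
$$E(\lambda,1_{\Sigma_i})(-i)\qquad\text{and}\qquad E(\lambda,1_{\Sigma_i})\big(\#\Sigma_i-(d-1-i)\big).$$
In each summand the sum of the two $k_j$ is independent of $\lambda$, and their difference is $\delta_i=\delta(\lambda,1_{\Sigma_i})$. So (4) becomes
$$e_n=3dl^2q^2+\text{constant}+\tfrac12\sum_i\delta_i^2 .$$

The registers in $S_0=\{a_\infty,b_1,\dots,b_k\}$ are used before all others. By (2), each $\Sigma_i$ either is contained in $S_0$ or contains $S_0$. In the first case the only lines involved are $\infty$ and $\tau^q$, and $\delta_i$ does not depend on $\nu$.

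In the second case, suppose $k'$ of the lines at points of $\Sigma_i$ equal $\tau^q$ and $k''$ do not. Then $k'>k''$. The constant line $\tau^q$ cuts out a subbundle $\mathcal O(-k'')$ of $E(\lambda,1_{\Sigma_i})$ with quotient $\mathcal O(-k')$. This extension splits, so $\delta_i=k'-k''$.

Apart from the $b_i$, the only register that can hold $\tau$ at time $M\nu$ is $b_*$, and it does so exactly when $\nu\in\mathcal N$. So $\delta_i$ is independent of $\nu$, except that it is larger by 2 when $\nu\in\mathcal N$ and $b_*\in\Sigma_i$. Since $b_*\in\Sigma_0$, the theorem follows. ∎

**Remark 3.3.** Write $V_{\xi,\tau}$ for the bundle $V_0$ of the proof. The curve depends only on $\Phi$, and whenever $\tau\notin\mathbb F_p(\omega,\xi)$,
$$V_{\xi,\tau}^{[p^m]}\cong V_{\Phi(\xi)^{p^m},\,\tau^{p^m}}.$$
After adding harmless Tests we may assume that all weights are positive. These bundles are then pairwise non-isomorphic. Indeed, the matrix entries of an isomorphism have fewer than $d/2$ poles, so they are constant because $X$ has gonality $d-1$. The matrix must then match up the lines, and it fixes $0$, $1$ and $\infty$. So up to a Frobenius twist, $\Phi$ itself occurs as Frobenius pull-back on a family of rank 2 bundles.

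Next we show that nothing more complicated than return sets can occur.

**Theorem 3.4.** Suppose $h$ defines a smooth curve $C$, and let $J$ be arbitrary. There is an $m>0$ such that for each large $r$, the restriction of $e_n-\mu q^2$ to $n=r+m\nu$ is a constant plus a finite sum of characteristic functions of return sets over $F$.

*Proof.* Let $W$ be the kernel bundle of a set of generators of $J$. We use Brenner's formula [3, §§5–6]. For suitable $q_1$, the Harder-Narasimhan quotients $U$ of $W^{[q_1]}$ are strongly semistable. Put $\eta=-\deg U/(q_1d\operatorname{rank}U)$. For large $n$, $e_n-\mu q^2$ is a periodic function plus the sum, over all $U$ and over $0\le i\le d-3$, of
$$h^1\big(U^{[q/q_1]}(\lceil q\eta\rceil+i)\big).$$

Choose $m$ to be a period of that function, with each $(p^m-1)q\eta$ integral for large $q$. Along $n=r+m\nu$, each term then has the form $h^1(U_\nu(i))$. Here the $U_\nu$ are semistable of fixed rank $k$ and fixed degree, and $U_{\nu+1}=U_\nu^{[p^m]}(-l)$ for a fixed $l$. It suffices to show that $\{\nu:h^1(U_\nu(i))\ge j\}$ is a return set for all $i$ and $j$.

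After a twist, we may assume that all semistable bundles of this rank and degree are globally generated with $H^1=0$. Choose an effective divisor $Z$ so large that none of them has a nonzero section vanishing on $Z$.

Such bundles, equipped with a trivialization along $Z$, have a quasi-projective fine moduli scheme $\mathcal M$. To see this, note that a pair of this kind determines a subspace $H^0\subset H^0(\mathcal O_Z)^k$ and a quotient of $H^0\otimes\mathcal O_C$. This identifies the pairs with a locally closed subscheme of a relative Quot scheme over a Grassmannian.

Trivialize $\mathcal O(-l)$ along $Z$. Pull the universal pair back $m$ times by the absolute Frobenius of $C\times\mathcal M$, and twist by $\mathcal O(-l)$. This gives an $F$-morphism $\Psi:\mathcal M^0\to\mathcal M$, where $\mathcal M^0$ is the open set on which the resulting bundle is semistable. The $U_\nu$ underlie an orbit of $\Psi$, and the condition $h^1(U(i))\ge j$ is closed on $\mathcal M$.

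Embed $\mathcal M$ in $\mathbb P^N$. There are finitely many tuples $\Psi_\alpha$ of forms, all of one degree, such that at each point of $\mathcal M^0$ every $\Psi_\alpha$ either vanishes or represents $\Psi$, and not all vanish. These tuples and the orbit are defined over a finitely generated field $F_0$. Choose $\tau_\alpha\in F$ linearly independent over $F_0$. Then $\Phi=\sum\tau_\alpha\Psi_\alpha$ is a polynomial self-map of $F^{N+1}$ that represents $\Psi$ at every point of the orbit. Take for $Y$ the cone over the closure of the locus $h^1(U(i))\ge j$. ∎

For questions about $\mu$, one curve of degree 4 is enough. By [2, Theorem 3.6], an ideal generated by $k+1$ forms of degree $l$ on a smooth quartic has $\mu\ge2l^2(k+1)/k$. Equality holds exactly when the kernel bundle is strongly semistable.

**Theorem 3.5.** Suppose $p$ is odd and $h=x^4+y^4+z^4$. From a return set $\mathcal N$ one can construct an ideal $J$, generated by forms of one degree, for which this lower bound is attained if and only if $\mathcal N$ is empty.

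*Proof.* Insert Test$(b_*,b_1)$ at the start of the program of Theorem 3.2. By Theorem 2.6 we get a bundle $V$ of degree $0$, on a curve $X$ defined over $\overline{\mathbb F}_p$, that is strongly semistable exactly when $\mathcal N$ is empty.

We transfer $V$ to the quartic $C$ by a device of Bogomolov and Tschinkel [1]. By [5, Proposition 8.1], over $\overline{\mathbb F}_p$ there is a separable map $\phi:X\to\mathbb P^1$ with all ramification indices at most 2. The quartic is a ramified double cover of the elliptic curve $E:\ v^2+y^4+z^4=0$. Take a branch point as the origin of $E$.

Choose a separable map $E\to\mathbb P^1$. Choose a finite field $F_1$ over which $E$, and all points of $E$ above the branch points of $\phi$, are rational. Pull $C\to E$ back by the Lang isogeny, which is étale with kernel $E(F_1)$. This gives an étale cover $C'\to C$ and a map $C'\to E\to\mathbb P^1$ whose ramification indices over the branch points of $\phi$ are all even. By Abhyankar's lemma, a component $C''$ of the normalization of $C'\times_{\mathbb P^1}X$ is étale over $C$.

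Pull $V$ back to $C''$, and let $U$ be the direct image on $C$. On a Galois closure of $C''\to C$, $U$ becomes a direct sum of conjugates of the pull-back of $V$. So $U$ has degree $0$, and it is strongly semistable exactly when $V$ is. Apply Lemma 3.1 to $U\oplus U^\vee$. ∎

## 4. Results for $J=(x,y,z)$

Now the curve itself must carry the data. Let $w$ be a weight with $1<|w|\le2$ and all $w_a\le\frac23$. Let $D$ be the least common denominator of the $w_a$. Put $d=D|w|$, $\Delta=d-D$, and
$$H=\prod_{a\in S}(x-ay)^{Dw_a},\qquad h=y^{\Delta}z^D-H .\tag{5}$$
Setting $y=1$, $x=t$ and $z=u$ gives the equation $u^D=H(t)$. The integers $D$ and $Dw_a$ have no common factor, so $h$ is irreducible. Let $\iota$ be the configuration with $\iota_a=a$.

**Lemma 4.1.** Suppose $\delta(\iota,w)=0$ and $q\ge2D$. Write $q=Dj+r$ with $0\le r<D$, and put
$$\delta_0=\delta(\iota^q,jDw),\qquad\delta_1=\delta(\iota^q,(j+1)Dw).$$
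Then $\delta_0\le2r$, $\delta_1\le2(D-r)$, and
$$e_n=\tfrac34dq^2-R(r)+\frac D{4d}\Big((D-r)\delta_0^2+r\delta_1^2\Big)+O(\Delta D^2).$$
Here $R(r)$ depends only on $h$ and $r$, and the implied constant is absolute.

*Proof.* The bounds on $\delta_0$ and $\delta_1$ come from Lemma 1.3, since $\delta(\iota^q,qw)=0$.

Let $B=A/h$, and let $W$ be the kernel of $(x,y,z):\mathcal O^3\to\mathcal O(1)$ on the curve. Put $\sigma_k=h^0(W^{[q]}(k))$. This is the dimension of the space of relations among $x^q,y^q,z^q$ with coefficients in $B_k$.

After setting $y=1$, $B_k=\bigoplus_{0\le i<D}u^iB_{k,i}$. Here $B_{k,i}\subset F[t]$ is spanned by the $t^\alpha H^\beta$ with $\alpha+D\beta\le k-i$. Write $k-i=D\beta_0+\alpha_0$ with $0\le\alpha_0<D$. The degrees of the spanning polynomials are at most $d\beta_0+\alpha_0$. Since $d\le2D$, they include every degree up to $d\beta_0+\alpha_0-\Delta$. So $B_{k,i}$ consists of polynomials of degree $\le(k-i)d/D$, and it contains all those of degree $\le(k-i)d/D-2\Delta$.

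The $u^i$-component of a relation reads
$$f_1t^q+f_2+f_3H^{j'}=0,\qquad f_1,f_2\in B_{k,i},\quad f_3\in B_{k,i'},$$
where $i'+q=i+Dj'$ and $0\le i'<D$. Thus $j'=j+1$ for $r$ values of $i$, and $j'=j$ for the other $D-r$.

Suppose $f_1,f_2\in B_{k,i}$ and $H^{j'}$ divides $f_1t^q+f_2$. The quotient has degree at most $(k-i')d/D-q\Delta/D$, so it lies in $B_{k,i'}$. Hence divisibility is the only condition. Since $j'Dw_a\le q$, it says that $(-f_2,f_1)$ is a section of $E(\iota^q,j'Dw)$ over the affine line.

Let $\delta$ stand for $\delta_0$ or $\delta_1$ according as $j'=j$ or $j+1$, and put
$$\chi=\frac dD(k-i)-\frac{dj'}2=\frac dD\Big(k-\frac{q+i+i'}2\Big).$$
Write $x_+=\max(x,0)$. By Lemma 1.3(3), the contribution of $i$ to $\sigma_k$ is
$$(\chi+\tfrac\delta2)_++(\chi-\tfrac\delta2)_++O(\Delta)=2\chi_++(\tfrac\delta2-|\chi|)_++O(\Delta).\tag{6}$$
It is exactly $0$ when $\chi<-\delta/2$. As $\delta\le2D$, we get $\sigma_k=0$ for $k<q/2-D$.

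Since $W^\vee\cong W(1)$, Serre duality gives $h^1(W^{[q]}(k))=\sigma_{q+d-3-k}$. This vanishes for $k>k_1=\lceil q/2\rceil+3D$, and then so does $(B/J^{[q]}B)_{k+q}$. Therefore
$$e_n=\sum_{k\le k_1}\big(\dim B_{k+q}-3\dim B_k+\sigma_k\big).$$

The first two terms sum to $\frac34dq^2$ plus a constant. In the third, only $O(D)$ values of $k$ matter, so the errors in (6) add up to $O(\Delta D^2)$. The sum of the terms $2\chi_+$ depends only on $r$. Finally, for fixed $i$, $\chi$ runs through a progression of step $d/D$. So $\sum_k(\frac\delta2-|\chi|)_+=\frac D{4d}\delta^2+O(D)$, and summing over $i$ finishes the proof. ∎

In the next two theorems, $F=\overline{\mathbb F_p(\theta)}$ and $J=(x,y,z)$.

**Theorem 4.2.** Let $\mathcal N$ be a return set over $F$. There are an irreducible $h$ of the form (5), integers $m>0$ and $n_0$, and a number $\gamma$, with the following properties. The sequence $e_n-\frac34dq^2$ is bounded, and for $n=n_0+m\nu$ with $\nu\ge0$,
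$$\nu\in\mathcal N\iff e_n-\tfrac34dq^2>\gamma .$$

*Proof.* Take $\Phi$, and $\xi=\xi(\theta)\in\mathbb F_p[\theta]^N$, as in Lemma 2.1. We use a machine as in Lemma 2.4, placed on the line as in section 2, and we adjoin the point $\theta$ to $S$. Let $o$ be the register meant for $\xi_1$, $o'$ the one meant for $0$, and $b$ the one meant for $\tau$. Below, $Q$ is large, and implied constants may depend on the machine but not on $Q$ or $\nu$.

We are forced to start from the configuration $\iota$. So we begin with two special steps, each having all $\varepsilon_a=1$.

- Step 0 has pair $\{o,o'\}$. Its exponent $\kappa_0$ is the least multiple of $q_0-1$ exceeding $Q/2$.
- Step 1 has pair $\{b,\theta\}$ and exponent $1$.

The later steps are ordinary instructions, described below. Define the $w(s)$ by Definition 2.5. The estimates (2) hold for $s\ge1$, and $w=w(0)$ satisfies
$$|w|>1,\qquad\big|\,w-\tfrac12 1_{\{o,o'\}}\big|=O(1/Q).\tag{7}$$
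So $w$ defines a curve (5), with $\Delta=O(D/Q)$.

We follow the two special steps by pulling back by the $Q$th power map and applying Lemma 1.4, as in the proof of Theorem 2.6. Step 0 leaves the line $c$ at each register $c$. At $\theta$ it leaves a line $\phi$ with
$$\frac{\phi-o'}{\phi-o}=\Big(\frac{\theta-o}{\theta-o'}\Big)^{\kappa_0-Q}.$$
So $\phi$ is a non-constant element of $\mathbb F_Q(\theta)$. Then $\psi=\phi^Q$ is non-constant and differs from $\theta$.

Step 1 leaves the line $b$ at $b$. At each other register $c$ it leaves $g(c)$, where $g$ is the Möbius transformation defined by
$$\frac{g(t)-\psi}{g(t)-b}=\frac{t-\psi}{t-\theta}.$$
The point $\theta$ has weight $0$ from now on. Since $g(\theta)=b$, applying $g^{-1}$ to all lines puts $\theta$ in register $b$ and $c$ in each other register $c$. A further Möbius transformation over $\mathbb F_Q$ puts $0,1,\infty$ in the three reserved registers, and a transcendental $\tau$ in $b$.

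The next steps erase all the other registers. They then compute the powers $\tau^{i+1}=(\tau^i)^2/\tau^{i-1}$ by Lemma 2.3, and write $\xi(\tau^2)$ into the data registers. This point has the same return set as $\xi(\theta)$.

After that we repeat the program of Lemma 2.4 forever, with $K=\mathbb F_p(\omega,\tau^2)$. Insert Waits so that the periodic part starts at a multiple $s_0$ of its period $M$, and so that step $s-1$ is Wait whenever $s=s_0+M\nu$. At such a time $s$, the registers $o$ and $o'$ hold the same value exactly when $\nu\in\mathcal N$.

No step fails, so $\delta(\iota,w)=0$. By Lemma 4.1, $e_n-\frac34dq^2$ is bounded.

Let $D'$ be the prime-to-$p$ part of $D$. By (1) and (3), $D'$ divides $Q^M-1$, and the denominator of $w_o(s_0)$ divides $D'$. As $0<w_o(s_0)<\frac1{10}$, we have $D'>10$.

Let $r$ be the largest power of $p$ that is at most $D/10$. Then $D/D'$ divides $r$. So for $s=s_0+M\nu$, the number $q=rQ^s$ is congruent to $r$ mod $D$. These $q$ define our progression $n=n_0+m\nu$, and they all exceed $2D$.

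Put $\beta=D/r-1$, so that $9\le\beta<10p$. Then $(j+1)Dw=r(Q^s+\beta)w$. By Lemma 1.3 and (7),
$$\delta_1/r=\delta\big(\iota^{Q^s},Q^sw'\big)+O(1/Q),\qquad\text{where}\quad w'=w+\tfrac\beta2Q^{-s}\,1_{\{o,o'\}} .$$

Each of $o$ and $o'$ has received an even number of Copies before time $s$. So $w'$ is the weight that Definition 2.5 produces when the Wait at step $s-1$ is given the pair $\{o,o'\}$ and the exponent $\beta/2\in[1,L]$. Equations (1) and (2) remain valid, so steps $0,\dots,s-2$ run as before. It follows that
$$\delta\big(\iota^{Q^s},Q^sw'\big)=\delta\big(\lambda,\ \tfrac\beta2 1_{\{o,o'\}}+w(s)\big),$$
where $\lambda$ is a Frobenius power of the contents of the registers at time $s$. Since $|w(s)|=O(1/Q)$, parts (2) and (4) of Lemma 1.3 give
$$\delta_1=\begin{cases}D-r+O(D/Q)&\text{if }\nu\in\mathcal N,\\ O(D/Q)&\text{if }\nu\notin\mathcal N.\end{cases}$$

Recall that $\delta_0\le2r$ and $r\le D/10$. Up to an error $O(D^3/Q)$, the quantity $(D-r)\delta_0^2+r\delta_1^2$ is therefore at least $0.81\,rD^2$ when $\nu\in\mathcal N$, and at most $0.4\,rD^2$ otherwise. The gap between these bounds exceeds $D^3/(25p)$, since $r>D/(10p)$. The error term in Lemma 4.1 is also $O(D^3/Q)$. So for large $Q$ a threshold $\gamma$ separates the two cases. ∎

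**Theorem 4.3.** There is an algorithm that takes the data $\Phi,\xi,Y$ of a return set $\mathcal N$ over $F$ and produces an irreducible $h$ of the form (5), such that $\mu=\frac34d$ if and only if $\mathcal N$ is empty.

*Proof.* Use the steps of the last proof, with Test$(o,o')$ inserted at the start of each period. Take any power $Q$ of $q_0$ with $Q>4L\cdot\#S$, $|w|\le2$ and all $w_a\le\frac23$. Every part of this construction is explicit. By Theorem 2.6, $\delta(\iota,w)=0$ exactly when $\mathcal N$ is empty.

On the normalization of the curve, project $W$ to its first two coordinates $(f_1,f_2)$. Over $t=\infty$ the section $z$ does not vanish, so there is no condition on $(f_1,f_2)$. Elsewhere the condition is that $u$ divide $f_1t+f_2$. At $P$ over $a$ we have $v_P(u)=w_a\le1$, so the condition there is $v_P(f_1a+f_2)\ge w_a$.

Thus on a further cover $W$ becomes a twist of $V(\iota,w)$. By Trivedi [13, Theorem 5.3], an irreducible plane curve has $\mu=\frac34d$ exactly when the pull-back of $W$ to its normalization is strongly semistable. ∎

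We end with three applications.

**Example 4.4.** Take $\Phi(a,b,c)=(a,\,ab,\,(1+a)c)$ and $\xi=(\theta,1,1)$, and let $Y$ be the hypersurface $c=1+b$. The return set consists of the $\nu$ with $(1+\theta)^\nu=1+\theta^\nu$. As Lech [6] observed, these are the powers of $p$.

Theorem 4.2 gives an irreducible plane curve for which $e_n-\frac34dq^2$ takes finitely many values and is not eventually periodic. By Szegő's theorem, a power series with such coefficients has the unit circle as a natural boundary. So the Hilbert-Kunz series $\sum e_nT^n$ of this curve is transcendental. It does not even satisfy a linear differential equation with polynomial coefficients. Theorem 3.2 gives the same conclusions for a three-generated ideal on a Fermat curve.

**Example 4.5.** Let $u(\nu)$ be a sequence of integers satisfying a linear recurrence of order $k$ with integer coefficients. The $2k$ elements $\theta^{\pm u(\nu+i)}$, $0\le i<k$, evolve under a monomial map. So $\{\nu:u(\nu)=0\}$ is a return set over $\overline{\mathbb F_p(\theta)}$. Skolem's problem asks for an algorithm deciding whether such a set is empty.

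By Theorem 4.3, for any one prime $p$, an algorithm computing the Hilbert-Kunz multiplicities of irreducible plane curves over $\overline{\mathbb F_p(\theta)}$ would solve Skolem's problem. So would an algorithm deciding whether a rank 2 bundle on a curve over this field is strongly semistable.

**Example 4.6.** Let $F=\overline{\mathbb F}_p$, and let $\alpha,\beta\in F^*$. The set $\{\nu:\alpha^\nu=\beta\}$ is a return set, for a map $\Phi$ that does not depend on $\alpha$ and $\beta$. So Theorem 3.2 realizes all these sets on a single Fermat curve, using three-generated ideals.

When $\beta=1$, the least period of $\nu\mapsto e_{m\nu}-\mu p^{2m\nu}$ is the multiplicative order of $\alpha$. When $\beta$ is a power of $\alpha$, the first $\nu$ at which the larger value occurs is its discrete logarithm. This gives precise content to the remark in [10] that the periodic terms are hard to calculate.
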